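\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\1}{\mathbf 1}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Emergence of the Kolmogorov--Zakharov energy cascade from arbitrary data
in the kinetic wave equation of the cubic Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}: We determine the large time behavior, in the inertial range, of the
isotropic weak solutions of the forced kinetic wave equation associated with the 3-d cubic
Schr\"odinger equation. The data need not be small, regular or monotone. When the condensate
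grows freely, every solution approaches the Kolmogorov--Zakharov spectrum $x^{-3/2}$, with an
amplitude of order $t^{-1/2}$. When the mass at low frequencies stays between two positive
constants, every solution approaches the corrected spectrum $x^{-3/2}(\ln x)^{-1/3}$. The
amplitudes are explicit and independent of the data. Both results follow from a Liouville theorem
for ancient solutions of the three waves equation that describes the interaction with a condensate.

\section{Introduction and main result.}

In the wave turbulence theory of the cubic Schr\"odinger equation in $\RR^3$, an isotropic
spectrum $f(t,x)$, $x=|k|^2$, driven by a force $\Phi\ge0$, satisfies
\begin{equation}\label{WKE}
\partial_tf_1=\iint\frac{\min_i\sqrt{x_i}}{\sqrt{x_1}}
\big[f_3f_4(f_1+f_2)-f_1f_2(f_3+f_4)\big]dx_3dx_4+\Phi(x_1),
\end{equation}
where $f_i=f(t,x_i)$ and $x_2=x_3+x_4-x_1>0$. The main prediction of the theory is that the injected
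energy travels to high frequencies along a universal spectrum. Dimensional analysis gives the
Kolmogorov--Zakharov (KZ) power $x^{-3/2}$, which has infinite mass at the origin and does not
solve (\ref{WKE}). A correcting factor $(\ln x)^{-1/3}$ was proposed in \cite{DNPZ,ZLF}. It was
computed formally, and observed numerically, in \cite{ZSKN}.

The injected mass travels in the opposite direction and may form a condensate, that is a Dirac
measure $n(t)\delta_0$ in the mass density $g=\sqrt xf$ (cf.\ \cite{EV,Lu}). The interactions that
involve the condensate contribute $n(t)\widetilde Q(f)$ to (\ref{WKE}), where
\begin{equation}\label{Q}
\sqrt x\,\widetilde Q(f)(x)=2\int_0^\infty f(y)\big[f(x+y)+f(x-y)\1_{y<x/2}-2f(x)\1_{y<x}\big]dy .
\end{equation}
For this three waves operator, global weak solutions were obtained in \cite{KV}. Local classical
solutions near the Rayleigh--Jeans equilibrium $x^{-1}$ were constructed by Escobedo \cite{E}, whose work
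is our starting point. The operator has a second stationary power law, $x^{-3/2}$ (cf.\ \cite{ZKN}). We
shall see that it governs the full equation (\ref{WKE}) at high frequencies, even when no
Dirac measure is present.

To our knowledge, the published results on KZ spectra for (\ref{WKE}) are perturbative and concern the
mass cascade $x^{-7/6}$. They give local solutions with this singularity \cite{EMV}, and nearby forced
stationary solutions \cite{CDG}. More recently, they give global stability and convergence for small
perturbations and small forces \cite{Wa}. Collot, Dietert and Germain \cite[Section 1.3]{CDG}
conjecture that forced solutions with \emph{arbitrary} data develop the KZ cascades. The purpose of
this work is to prove this for the energy cascade.

The source $S=\sqrt x\,\Phi$ is a finite nonnegative measure supported in $[0,R_S]$, $R_S\ge1$.
We denote
\[
\eta=\int dS,\qquad P=\int x\,dS>0,\qquad \kappa=4(\pi-4\ln2).
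\]
We use the weak formulation of \cite{EV} (cf.\ Subsection \ref{ded}). Given three frequencies,
call them $a\ge b\ge c\ge0$, put $d=(b+c-a)_+$, and define
\begin{equation}\label{G}
\G\varphi=\frac{1}{3\sqrt{ab}}\Big\{\varphi(a+b-c)+\varphi(a-b+c)-2\varphi(a)
+\sqrt{\tfrac dc}\,\big[\varphi(a)+\varphi(d)-\varphi(b)-\varphi(c)\big]\Big\}.
\end{equation}
The last term is absent if $d=0$, and $\G\varphi=0$ if $b=0$. Notice that
$|\G\varphi|\le2\|\varphi'\|_\infty$. A \emph{solution} is a measurable family $(g_t)_{t\ge0}$ of finite
nonnegative measures on $[0,\infty)$, with mass locally bounded in time and $\int x\,dg_0<\infty$,
such that
\begin{equation}\label{weak}
\int\varphi\,dg_t=\int\varphi\,dg_0+\int_0^t\!\!\iiint\G\varphi\,dg_s^{\otimes3}ds+t\int\varphi\,dS
\end{equation}
for all bounded Lipschitz $\varphi$ with $\varphi(0)=0$. This leaves free the condensate's density
$n(t)=g_t(\{0\})$. The solution is \emph{conservative} if (\ref{weak}) also holds for $\varphi=1$,
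which then determines $n$. Conservative solutions exist for all data. So do solutions with any prescribed
$n(t)$ lying between two positive constants (Proposition \ref{exist}).

\begin{theo}\label{main}
Let $g$ be any solution and let $L>1$.

\noindent(i) Suppose that $g$ is conservative. Suppose also that $S\ge\sigma\,dx$ on some interval, for
some $\sigma>0$, or else that $n(0)>0$. Then $n(t)=\eta t+O(\ln t)$ and
\begin{equation}\label{law1}
\sqrt t\;g_t([r,Lr])\longrightarrow\Big(\frac{P}{\kappa\eta}\Big)^{1/2}\ln L
\qquad\text{as }r\to\infty,\ \ \frac r{t^{3/2}}\to0 .
\end{equation}
(ii) Suppose that, for some $R_0\ge0$ and $A\ge1$,
\begin{equation}\label{H}
g_t([0,R_0])\ge A^{-1},\qquad g_t([0,2R_0])\le A,\qquad\forall t\ge0 .
\end{equation}
Then, for $t\to\infty$,
\begin{equation}\label{law2}
(\ln r)^{1/3}g_t([r,Lr])\longrightarrow\Big(\frac{2P}{3\kappa}\Big)^{1/3}\ln L
\qquad\text{as }r\to\infty,\ \ \frac r{t(\ln t)^{1/3}}\to0 .
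\end{equation}
\end{theo}

In terms of $f$, and in the mean over frequency shells, these limits read respectively
\[
f(t,x)\sim\Big(\frac{P}{\kappa\eta\,t}\Big)^{1/2}x^{-3/2}
\qquad\text{and}\qquad
f(t,x)\sim\Big(\frac{P}{6(\pi-4\ln2)}\Big)^{1/3}\frac{x^{-3/2}}{(\ln x)^{1/3}} .
\]
Part (i) applies to every continuous, compactly supported force $\Phi\ge0$, $\Phi\not\equiv0$, and to
all data, including $g_0=0$. Part (ii) applies, with $R_0=0$, whenever the condensate's density is kept
between two positive constants. Neither part needs uniqueness of weak solutions. Both ranges of $r$
are optimal, since the energy at time $t$ is $O(t)$.

The strategy is to rescale the solution at a high frequency and to classify the limits, as is done for
elliptic equations in \cite{GS}. Seen from the frequency $r$, all the mass at lower frequencies acts as
a condensate, so the limits solve the three waves equation. Compactness comes from a
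Hamilton--Jacobi inequality for the mass above a given frequency. For the classification, we observe
that $x^{-3/2}$ is a lower barrier for $\widetilde Q$ among \emph{all} nonnegative functions. The
excess over this barrier carries no energy flux, and we show that it must vanish.

\subsection{Functional setting}
For a measure $g$ on $(0,\infty)$ and $f=g/\sqrt x$, the weak form of (\ref{Q}) is
\[
\mathcal Q(g)[\varphi]=\iint\D\varphi(x,y)\,df(x)df(y),\qquad
\D\varphi=\varphi(x+y)+\varphi(|x-y|)-2\varphi(\max(x,y)).
\]
Let $\mathcal T$ be the set of $\varphi\in C^2_c([0,\infty))$ that equal $\varphi'(0)x$ near the origin.
An \emph{ancient solution} with coefficient $\alpha(t)$ and flux $p(t)$ is a family $(g_t)_{t\le0}$ of
nonnegative Radon measures on $(0,\infty)$ such that, for some $B<\infty$,
\begin{equation}\label{anc}
\sup_{t\le0,\,r>0}g_t([r,2r])\le B,\qquad
\frac d{dt}\int\varphi\,dg_t=\alpha(t)\,\mathcal Q(g_t)[\varphi]+p(t)\varphi'(0),\quad\forall\varphi\in\mathcal T,
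\end{equation}
the equation being understood after integration in time. The last term is a source of energy placed
at the origin.

\begin{theo}\label{liou}
The only ancient solution with $\alpha\equiv1$ and constant flux $p\equiv P>0$ is
$f(t,x)=\sqrt{P/\kappa}\;x^{-3/2}$.
\end{theo}

\begin{rem}[\upshape\bfseries On the hypothesis (\ref{H})]
With $R_0>0$, part (ii) also covers the regime $n\equiv0$ of \cite{CDG}, in which the mass reaching the
origin is removed. In that regime (\ref{H}) remains an assumption. Some condition is needed there:
$g_t=t\delta_1$ is a solution for $S=\delta_1$. We do not prove convergence at fixed frequencies, and we
say nothing of the inverse cascade.
\end{rem}

\begin{rem}[\upshape\bfseries On the mode of convergence]
If $g_0$ and $S$ are carried by the integers, there is a solution with the same property. A pointwise
version of Theorem \ref{main} is then false in this generality.
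\end{rem}

\begin{rem}[\upshape\bfseries On the constant]
In the units of \cite{ZSKN}, (\ref{law2}) becomes $n_k\sim C_dP_0^{1/3}k^{-3}(\ln k)^{-1/3}$ with
$C_d=(24\pi^4\kappa)^{-1/3}\approx6.62\times10^{-2}$. The value proposed there is
$5.26\times10^{-2}$. That formal computation identifies the logarithms of the four frequencies, whereas
in the dominant interactions one frequency is far below the other three.
\end{rem}

{\bf Plan of the paper.} The basic inequalities are gathered in Section \ref{SG}. The mass and the
spectrum of a solution are estimated in Sections \ref{Sm} and \ref{SY}. Theorem \ref{liou} is proved in
Section \ref{SL} and Theorem \ref{main} in Section \ref{SM}. The Appendix contains the deduction of
(\ref{weak}), the existence of solutions and the value of $\kappa$.

\section{About the operator $\G$.}\label{SG}

Fix smooth functions $\vartheta$ and $\psi$, positive on $(0,\infty)$ and equal to $x$ on $[0,1]$, with
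$\vartheta=x^{-1/4}$ and $\psi=1$ on $[2,\infty)$. Let $\phi(x)=1-(1-x)_+^2$. For a solution $g$ define
\begin{gather*}
m(t,r)=g_t([0,r]),\qquad m^*(t,r)=\sup_{x\ge r}(r/x)^{1/2}m(t,x),\\
Y(t,r)=\int\vartheta(x/r)\,dg_t,\qquad e(t,r)=\int\phi(x/r)\,dg_t .
\end{gather*}
Thus $Y$ measures the mass at frequencies comparable with $r$, and $e$ the mass above $r$. Constants
hidden in $\lesssim$ may depend on $S$, $g_0$, $A$ and $R_0$.

If $\varphi$ is concave, both parts of (\ref{G}) are nonpositive, because $d\le c\le b\le a$ and
$a+d=b+c$ when $d>0$. This is the monotonicity formula of \cite{Lu,EV}. It gives
\begin{equation}\label{energy}
Y(t,r)\lesssim e(t,r)\lesssim(1+t)\min(1,r^{-1}),\qquad\int x\,dg_t\lesssim1+t .
\end{equation}

\begin{lem}\label{kernel}
Let $\varphi$ be bounded and linear near the origin, with $|\varphi''|\lesssim x^{-2}$. Then
\begin{equation}\label{Gb}
|\G\varphi|\le C_\varphi\,\vartheta(a)\vartheta(b)\min(1,b^{-1/2}),\qquad
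\iiint|\G[\varphi(\cdot/R)]|\,dg_t^{\otimes3}\le\frac{C_\varphi}R\,m^*(t,R)\,Y(t,R)^2 .
\end{equation}
\end{lem}
\begin{proof}
For small $a$, $\G\varphi=0$. Otherwise, if $b\le a/2$, then $d=0$ and
$|\G\varphi|\lesssim b^{3/2}a^{-5/2}$. If $b>a/2$, then $|\G\varphi|\lesssim a^{-1}$. This proves the first
bound. For the second, use $\G[\varphi(\cdot/R)](Ra,Rb,Rc)=R^{-1}\G\varphi(a,b,c)$ and integrate first
over $c\le b$.
\end{proof}

\begin{lem}\label{pers}
Let $R\ge R_S$. Then
\begin{equation}\label{ode}
|R\,\partial_tY(t,R)-P|\lesssim m^*(t,R)\,Y(t,R)^2 .
\end{equation}
Moreover, there is $\gamma>0$ with the following property. Suppose that $m^*(s,R)\le M$ on
$[t-\tau,t]$, $Z\ge Y(t,R)+M^{-1/2}$ and $\tau\le\gamma R/(MZ)$. Then, for $s\in[t-\tau,t]$,
\[
Y(s,R)\le2Z,\qquad|e(s,R)-e(t,R)|\lesssim Z .
\]
\end{lem}
\begin{proof}
Inequality (\ref{ode}) is (\ref{Gb}) for $\varphi=\vartheta$. It gives
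$R|\partial_sY|\lesssim M(Z^2+Y^2)$, so $Y\le2Z$ if $\gamma$ is small. By (\ref{Gb}) for $\varphi=\psi$,
the integral $\int\psi(x/R)dg_s$ varies by $O(Z)$ on $[t-\tau,t]$. It differs from $e(s,R)$ by $O(Z)$,
because $|\phi-\psi|\lesssim\vartheta$.
\end{proof}

The next Lemma says that mass cannot remain for long at intermediate frequencies. It is a Hopf--Lax
inequality, of the kind used for Hamilton--Jacobi equations with rough coefficients in \cite{CS}.

\begin{lem}\label{HJ}
Let $v>0$, $\underline m>0$ and $\ell\ge0$ be piecewise continuous functions on $[r,R]$, and let
$\tau=\int_r^Rd\rho/v\le t$. Suppose that, for $s\in[t-\tau,t]$ and $\rho\in[r,R]$,
\[
m(s,\ell(\rho))\ge\underline m(\rho),\qquad m(s,2\ell(\rho))\le\overline m(\rho).
\]
Then
\[
e(t,r)-e(t-\tau,R)\lesssim\int_r^R\Big(\frac{\min(1,\rho)}{v}+\frac v{\underline m}
+\frac{\ell\,\overline m}{\rho}\Big)\frac{d\rho}\rho .
\]
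\end{lem}
\begin{proof}
Let $w=\int_{(2\ell,\rho]}(x/\rho)\,dg_s$. Since $\phi$ is concave, we may keep in (\ref{weak}) only the
triples with $c\le\ell$ and $2\ell<b\le a\le\rho$. For them $b-c\ge b/2$, and $\phi''=-2$ on $(0,1)$, so that
$3\G[\phi(\cdot/\rho)]\le-b^{3/2}a^{-1/2}/(4\rho^2)$. Restrict further $a$ and $b$ to a common interval
$I_j=(2^{-j-1}\rho,2^{-j}\rho]\cap(2\ell,\infty)$. By the Cauchy--Schwarz inequality,
$\sum2^{-j}g_s(I_j)^2\ge w^2/2$. Hence, for some constants $C$ and $\gamma'>0$,
\begin{equation}\label{coer}
\rho\,\partial_se(s,\rho)\le C\min(1,\rho)-\gamma'\,m(s,\ell)\,w^2 .
\end{equation}
On the other hand $-\rho\,\partial_\rho e\le2w+4\ell\,m(s,2\ell)/\rho$. Along the curve
$\dot\rho=-v(\rho)$, which joins $(t-\tau,R)$ to $(t,r)$, we obtain
\[
\rho\,\frac d{ds}e(s,\rho(s))\le C\min(1,\rho)+\frac{v^2}{\gamma'\underline m}+\frac{4v\ell\,\overline m}\rho .
\]
Integration with $|ds|=d\rho/v$ ends the proof.
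\end{proof}

Two elementary facts will be used together. If $R_k=2^kr$, then considering separately $x\le r$,
$r<x\le R_j/2$ and $x>R_j/2$, one finds
\begin{equation}\label{sum}
\sum_{k=0}^j\vartheta(x/R_k)\lesssim\phi(x/r)-\phi(x/R_j)+\vartheta(x/R_j).
\end{equation}
The second fact is a form of Widman's hole filling \cite{Wi}.

\begin{lem}\label{hole}
Let $Y_k\ge0$, $\omega\ge0$, $C_1>1$ and $\Sigma_j=Y_0+\dots+Y_j$. Suppose that
$\Sigma_j\le C_1(Y_j+(j+1)\omega)$ for $j\le N$. Then $Y_0\le(1-C_1^{-1})^N\Sigma_N+C\omega$, where $C$
depends only on $C_1$.
\end{lem}
\begin{proof}
Iterate the inequality $\Sigma_{j-1}=\Sigma_j-Y_j\le(1-C_1^{-1})\Sigma_j+(j+1)\omega$.
\end{proof}

\section{Estimates of the mass $m(t,r)$.}\label{Sm}

\subsection{When the solution is conservative.}
Condensation in finite time is known for suitable data without forcing \cite{EV,Lu}. We first show
that a source produces it from all data.

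\begin{lem}\label{cond}
If $g$ is conservative and $S\ge\sigma\,dx$ on an interval, then $n(t)>0$ for some $t$.
\end{lem}
\begin{proof}
Let $\varphi_r=(1-x/r)_+$ and $u(t,r)=\int\varphi_r\,dg_t$. Since $\G\varphi_r\ge0$, $u$ is nondecreasing
in $t$. It is also nondecreasing in $r$, and $u(t,0+)=n(t)$. For $b\ge r$ and $z=a-b$,
\begin{equation}\label{star}
3\sqrt{ab}\,\G\varphi_r=\varphi_r(c+z)+\sqrt{d/c}\,\big(\varphi_r(d)-\varphi_r(c)\big),\qquad d=(c-z)_+ .
\end{equation}

\emph{Step 1: a lower bound at small frequencies.} Let $S\ge\sigma\,dx$ on $[x_0,x_0+4\delta]$, with
$0<\delta\le x_0$. Let $\varphi$ be the tent function of height one over a subinterval $J$. Then
\[
\varphi(x+y)+\varphi(x-y)-2\varphi(x)\ge-8y|J|^{-1}\varphi(x),
\]
and so $\G\varphi\gtrsim-|J|^{-1}(\varphi(a)+\varphi(b)+\varphi(c))$. For $t\le T$ it follows that
\[
\frac d{dt}\int\varphi\,dg_t\ge\frac{\sigma|J|}2-\frac{C_T}{|J|}\int\varphi\,dg_t,
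\]
and then $g_t(J)\gtrsim_T|J|^2$ for $1\le t\le T$. Consequently, if $[z_0,z_0+h]\subset[0,\delta]$,
\begin{equation}\label{pairs}
g_t^{\otimes2}\{(a,b)\in[x_0+\delta,x_0+4\delta]^2:\ z_0\le a-b\le z_0+h\}\gtrsim_Th^4 .
\end{equation}

Let $r_*=\inf\{r:u(t,r)>0\text{ for some }t\}\le x_0$, and suppose that $r_*>0$. Then no $g_t$ charges
$[0,r_*)$. Take $4\varepsilon<\min(r_*,\delta)$. For large $t$, $g_t$ charges $[r_*,r_*+\varepsilon]$.
If $c$ lies in this interval and $2\varepsilon\le z\le3\varepsilon$, then (\ref{star}) is positive for
$r=r_*$. By (\ref{pairs}), $u(t,r_*)$ becomes positive, a contradiction. Hence $r_*=0$, and
$m(t,\delta)\gtrsim1$ for $t\ge t_1$, with some $t_1\ge1$.

Now let $r,c\le\delta$. Take $z\in[0,r/4]$ if $c\le r/2$, and $z\in[c-3r/8,c-r/8]$ if $c>r/2$. In both
cases (\ref{star}) is $\gtrsim\sqrt r$. Integrating over $[t_1,t_1+1]$ and using (\ref{pairs}),
\begin{equation}\label{seed}
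u(t,r)\gtrsim r^5,\qquad t\ge t_1+1,\quad r\le\delta .
\end{equation}

\emph{Step 2: amplification.} If $c<r\le b$ and $z\le r/4$, then (\ref{star}) is at least
$\varphi_r(c)/2$. This is clear if $z\le(r-c)/2$. Otherwise $c\ge2z$, and (\ref{star}) is at least
$(\varphi_r(c)-z/r)_++2^{-1/2}z/r$. Cutting $[r,R]$ into intervals of length at most $r/4$, we deduce
\begin{equation}\label{amp}
\partial_t\ln u(t,r)\gtrsim rR^{-2}g_t([r,R])^2,\qquad R\ge2r,\quad r\le\delta,\quad t\ge t_1+1 .
\end{equation}
It follows that $u(t,r)\to\infty$ as $t\to\infty$, for each $r\le\delta$. Otherwise $m(t,r/2)\le2u(t,r)$
would be bounded. But by mass conservation and (\ref{energy}), $m(t,R)\gtrsim t$ for some fixed $R$. Then
(\ref{amp}) would make $u(t,r/2)$ unbounded.

\emph{Step 3: iteration.} Fix $r_0$ small, and let $r_{j+1}=r_j^{5/4}$ and $\rho_j=r_j^{3/2}$. Choose
$s_0\ge t_1+1$ with $u(s_0,r_0)\ge1$. Given $s_j$, there is $s_{j+1}\in[s_j,s_j+r_j^{1/8}]$ such that
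\[
u(s_{j+1},\rho_j)\ge1\qquad\text{or}\qquad g_{s_{j+1}}([\rho_j,r_j])\le r_j^{1/8}.
\]
If not, by (\ref{amp}), $\ln u(\cdot,\rho_j)$ would increase by $\gtrsim r_j^{-1/8}$ on this interval,
while staying in $[-C\ln(1/r_j),0]$ by (\ref{seed}). In the second case
\[
u(s_{j+1},r_{j+1})\ge(1-r_j^{1/4})\,m(s_{j+1},\rho_j)\ge(1-r_j^{1/4})\big(u(s_j,r_j)-r_j^{1/8}\big).
\]
In both cases $u_j=\min(1,u(s_j,r_j))$ satisfies $u_{j+1}\ge u_j-2r_j^{1/8}$. For $r_0$ small,
$\sum r_j^{1/8}<1/4$. Then $s_j$ converges to a finite time, at which $n\ge1/2$.
\end{proof}

\begin{prop}\label{massA}
Under the hypotheses of Theorem \ref{main}(i), $g_t((0,\infty))=O(\ln t)$ and $n(t)=\eta t+O(\ln t)$.
\end{prop}
\begin{proof}
By Lemma \ref{cond} and the monotonicity of $u$, $n(s)\gtrsim1$ for large $s$. Apply Lemma \ref{HJ} on
$[\varepsilon,t/4]$ with $\ell=0$ and $v=\min(1,\sqrt\rho)$. Then $\tau\le t/2$ for large $t$, and
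$e(t-\tau,t/4)\lesssim1$ by (\ref{energy}). Hence $e(t,\varepsilon)\lesssim\ln t$ uniformly in
$\varepsilon$. Let $\varepsilon\to0$ and use the conservation of mass.
\end{proof}

\subsection{When the mass at low frequencies is bounded.}
\begin{prop}\label{massB}
Suppose that (\ref{H}) holds, and let $\mu(r)=(\ln r)^{2/3}$. For all large $r$,
\[
m^*(t,r)\lesssim\mu(r)\quad\forall t\ge0,\qquad\qquad m(t,r)\gtrsim\mu(r)\quad\forall t\ge\sqrt r .
\]
\end{prop}
\begin{proof}
Fix $T>0$. We find $U\ge1$ and $r_0$, independent of $T$, such that for $r\ge r_0$ the property
\begin{equation}\label{boot}
m(s,x)\le U\mu(x),\qquad\forall s\le T,\ \forall x\ge2r,
\end{equation}
implies $m(t,r)\le U\mu(r)$ for $t\le T$. The mass is bounded on $[0,T]$, so (\ref{boot}) holds for
large $r$. A downward induction on dyadic ranges then gives $m(t,r)\le U\mu(r)$ for all $r\ge r_0$, which
is the upper bound.

In the rest of the proof $r$ is large in terms of $U$, and hidden constants do not depend on $T$, $U$ or
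$r$. Put $M=2U\mu(r)$. By (\ref{boot}), $m(s,x)\le M\max(1,x/r^2)^{1/8}$ for all $x$. Therefore
\begin{equation}\label{M}
m^*(s,\rho)\le M\quad(\rho\le r^2),\qquad\sum_{1\le2^k\le r^2}Y(s,2^k)\lesssim M .
\end{equation}

\emph{Step 1: lower bound.} By (\ref{ode}) and (\ref{M}), $\rho\,\partial_sY\ge P-CMY^2$ for
$R_S\le\rho\le r^2$. Hence $Y(s,\rho)\gtrsim M^{-1/2}$ for $s\ge\rho$. Let $M^{16}\le\ell\le r^2$, and sum
over the dyadic $\rho\in[\ell^{1/4},\ell^{1/2}]$. The frequencies $x\le\ell$ contribute
$\lesssim m(s,\ell)$ to the sum, and the others $\lesssim M\ell^{-1/8}\le M^{-1}$. Thus
\begin{equation}\label{low}
m(s,\ell)\gtrsim M^{-1/2}\ln\ell,\qquad M^{16}\le\ell\le r^2,\quad\sqrt\ell\le s\le T .
\end{equation}
Once (\ref{boot}) is established, the case $\ell=r$ is the lower bound of the Proposition.

\emph{Step 2: descent to the origin.} Let $\varepsilon=R_0$ if $R_0>0$, and let $\varepsilon>0$ be
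arbitrary if $R_0=0$. Let $R'\le r^2$ be large. We apply Lemma \ref{HJ} on $[\varepsilon,R']$ with
$v=(\min(1,\rho)\,\underline m)^{1/2}$ and the following choices.
\begin{itemize}
\item For $\rho\le M^{32}$: $\ell=R_0$, $\underline m=A^{-1}$, $\overline m=A$.
\item For $\rho>M^{32}$: $\ell=\sqrt\rho$, $\underline m=\max(A^{-1},C^{-1}M^{-1/2}\ln\rho)$, $\overline m=M$.
\end{itemize}
The time of descent is $\tau\le C_2R'$, with $C_2\ge1$. If $2C_2R'\le t\le T$, these choices are allowed by
(\ref{H}) and (\ref{low}). The terms with $\ell\,\overline m$ contribute $O(1)$, and we obtain
\begin{equation}\label{desc}
e(t,\varepsilon)-e(t-\tau,R')\lesssim\ln M+M^{1/4}\sqrt{\ln r}\lesssim U^{1/4}\mu(r).
\end{equation}

\emph{Step 3: upper bound.} If $t$ is bounded by a constant, then $m(t,r)\lesssim1$. If $t$ is large and
$t\le r^2$, take $R'=t/(2C_2)$. Then $e(t-\tau,R')\lesssim1$ by (\ref{energy}), and (\ref{desc}) gives
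$m(t,r)\lesssim U^{1/4}\mu(r)$.

Suppose that $t\ge r^2$. By (\ref{M}) there is $R\in[2r,r^2]$ such that
\[
Z:=Y(t,R)+M^{-1/2}\lesssim U(\ln r)^{-1/3}.
\]
Take $R'=R/\sqrt{\ln r}$. Since $MZ\lesssim U^2(\ln r)^{1/3}$, we have $\tau\le\gamma R/(MZ)$, and Lemma
\ref{pers} applies. Using also $e(s,R')-e(s,R)\lesssim(R/R')Y(s,R)$,
\[
e(t-\tau,R')-e(t,R)\lesssim\frac R{R'}Z\lesssim U(\ln r)^{1/6}\le\mu(r).
\]
With (\ref{desc}), this gives $e(t,\varepsilon)-e(t,R)\lesssim U^{1/4}\mu(r)$. Now
$\phi(x/\varepsilon)-\phi(x/R)$ is nonnegative, and at least $1/4$ on $[\varepsilon,r]$. By (\ref{H}),
letting $\varepsilon\to0$ if $R_0=0$, we find again $m(t,r)\lesssim U^{1/4}\mu(r)$.

It remains to fix $U$ large, and then $r_0$.
\end{proof}

\section{Estimate of the spectrum $Y(t,r)$.}\label{SY}
From now on $\mu=\mu(t,r)$ denotes $t$ in case (i) of Theorem \ref{main}, and $(\ln r)^{2/3}$ in case (ii).

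\begin{prop}\label{Yb}
In both cases, $Y(t,r)\lesssim\mu(t,r)^{-1/2}$ for all large $t$ and $r$.
\end{prop}
\begin{proof}
Let $\omega=\mu^{-1/2}$. If $r\ge t\sqrt\mu$, the bound follows from (\ref{energy}). Otherwise let
$R_j=2^jr$ and $Y_j=Y(t,R_j)$. Let $N$ be the largest integer such that $R_N\le t\sqrt\mu$ and, in case
(ii), also $R_N\le r^2$. Put $\ell=0$ in case (i) and $\ell=\sqrt r$ in case (ii). By Propositions
\ref{massA} and \ref{massB}, for $s\in[t/2,t]$ and $\rho\in[r,R_N]$,
\[
m(s,\ell)\gtrsim\mu,\qquad m^*(s,\rho)\lesssim\mu .
\]
Fix $j\le N$ and let $Z=Y_j+\omega$. Apply Lemma \ref{HJ} on $[r,R_j]$ with
\[
v(\rho)=C_3\big(\sqrt\mu+\mu Z\sqrt{\rho/R_j}\,\big).
\]
Then $\tau\le2R_j/(C_3\mu Z)$. For a large constant $C_3$, $\tau\le t/2$ and Lemma \ref{pers} applies at
the frequency $R_j$. The term with $\ell\,\overline m$ contributes $\lesssim\mu\ell/r\lesssim\omega$. Hence
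\[
e(t,r)-e(t,R_j)\lesssim Y_j+(j+1)\omega .
\]
By (\ref{sum}), the hypothesis of Lemma \ref{hole} is satisfied.

We claim that $\Sigma_N\lesssim(N+1)\omega$. If $2R_N>t\sqrt\mu$, then $Y_N\lesssim\omega$ by
(\ref{energy}), and the claim follows from the inequality just proved. Otherwise we are in case (ii)
with $2R_N>r^2$. Then, as in (\ref{M}), $\Sigma_N\lesssim\mu=\omega\ln r\lesssim(N+1)\omega$. Lemma
\ref{hole} now gives $Y_0\lesssim\omega$.
\end{proof}

\section{Proof of Theorem \ref{liou}}\label{SL}

Let $K(r,x,y)=(r+x+y-2\max(r,x,y))_+$. Then $\D\varphi(x,y)=\int K(r,x,y)\varphi''(r)dr$, and so
\begin{equation}\label{I}
\mathcal Q(g)[\varphi]=\int_0^\infty\varphi''(r)I[f](r)\,dr,\qquad I[f](r)=\iint K(r,x,y)\,df(x)df(y).
\end{equation}
For $f_0=x^{-3/2}$, $I[f_0]$ is constant by homogeneity. Its value is $\kappa$ (Subsection \ref{kap}).
Thus $\widetilde Q(f_0)=0$, and $\lambda f_0$ satisfies (\ref{anc}) with $\alpha=1$ and $p=\kappa\lambda^2$.

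For $\varphi$ as in Lemma \ref{kernel}, the case $c=0$ of that Lemma reads
\begin{equation}\label{Db}
|\D\varphi(x,y)|\le C_\varphi\sqrt{xy}\;\vartheta(x)\vartheta(y).
\end{equation}
An ancient solution then satisfies $\int_r^{2r}I[f]\lesssim r$ and $\int_0^rx\,dg\lesssim r$. By
approximation, (\ref{anc}) extends to $\varphi=\vartheta$, and to compactly supported $\varphi$ with
$\varphi(0)=0$ and $\varphi'$ Lipschitz.

Fix $0<p_-\le p_+$ and $B$. Let $\K$ be the set of ancient solutions with $\alpha\equiv1$,
$p_-\le p(t)\le p_+$ and bound $B$. In this Section, constants depend on $p_\pm$ and $B$. The set $\K$ is
invariant under the maps $g_t(\cdot)\mapsto g_{t_0+Rt}(R\,\cdot)$, for $t_0\le0$ and $R>0$. By (\ref{Db})
and Ascoli's Theorem, it is compact for vague convergence at each time, the fluxes converging
weakly-$*$.

\subsection{Regularity.}
\begin{lem}\label{reg}
There is $\Lambda>1$ such that $g_t([R/\Lambda,\Lambda R])\gtrsim1$ for all $g\in\K$, $t\le0$ and $R>0$.
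Moreover $f$ is a function, $|\partial_x^jf|\lesssim x^{-3/2-j}$ for $j\le2$, and
$\partial_tf=\widetilde Q(f)$ holds pointwise with a continuous right hand side.
\end{lem}
\begin{proof}
By (\ref{Db}), $R\,\partial_tY\ge p_--CY^2$ on $(-\infty,0]$. Since $Y\ge0$, this forces $Y\gtrsim1$. The first
assertion follows, because the frequencies outside $[R/\Lambda,\Lambda R]$ contribute
$O(\Lambda^{-1/4})$ to $Y$.

With a smooth cut-off, write $f=f^<+f^>$, where $f^<$ is supported in $(0,1/8]$ and $f^>$ in
$[1/16,\infty)$. Let $F$ be the even extension of $f^>$, and let $V(x)=f^>((0,x))+\frac12f^>(\{x\})$. On
$(1/2,4)$ the equation reads
\[
\sqrt x\,\partial_tf+\mathcal Lf=F*F-4Vf,\qquad
\mathcal Lu=2\int\big[2u-u(\cdot+y)-u(\cdot-y)\big]df^<(y).
\]
The symbol of $\mathcal L$ is $4\int(1-\cos\xi y)\,df^<(y)$. It is $\lesssim|\xi|^{1/2}$ by (\ref{anc}). For
large $|\xi|$ it is $\gtrsim|\xi|^{1/2}$, by the first assertion with $R=1/(\Lambda|\xi|)$.

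Suppose that $F$ is bounded in $H^s(\RR)$, uniformly in $g\in\K$ and $t\le0$. This is true for
$s=-5/8$, since $F$ is a bounded measure. We show that it then holds for $s+1/4$. Let
$\chi\in C_c^\infty(1/2,4)$ equal one on $[3/4,3]$, and let $u=\chi f$. Let $\beta$ be a smooth positive
function, equal to $x^{-1/2}$ on $[1/2,4]$ and constant outside a compact set. Then
\[
\partial_tu+\beta\mathcal Lu=\beta\chi\,(F*F-4Vf)+\beta[\mathcal L,\chi]f .
\]
The right hand side is bounded in $H^s$, for the following reasons.
\begin{itemize}
\item $F*F$ is the convolution of $F$ with a bounded measure.
\item The commutator has norm $\lesssim\|F\|_{H^s}\int y\,df^<$.
\item $\chi Vf$ is a bounded measure, which suffices for $s=-5/8$. For $s>-1/2$, $V$ is bounded in
$H^{s+1}_{\rm loc}$, and $H^{s+1}\cdot H^s\subset H^s$.
\end{itemize}
Let $\Delta_k$ be the Littlewood--Paley projections and $u_k=\Delta_ku$. The commutator $[\Delta_k,\beta]$
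has norm $\lesssim2^{-ks}$ from $H^{s-1}$ to $L^2$ (cf.\ \cite[Chapter 2]{BCD}), and $\mathcal Lu$ is
bounded in $H^{s-1/2}$. Hence $\|\partial_tu_k+\beta\mathcal Lu_k\|_2\lesssim2^{-ks}$. Multiplying by
$u_k/\beta$, we get for large $k$
\[
\frac d{dt}\int\frac{u_k^2}\beta+C^{-1}2^{k/2}\|u_k\|_2^2\le C2^{-ks}\|u_k\|_2 .
\]
As $\|u_k\|_2$ is bounded on $(-\infty,0]$, it follows that $\|u_k\|_2\lesssim2^{-k(s+1/2)}$. So $u$ is bounded
in $H^{s'}$, $s'=s+1/4$. By the invariance of $\K$, the smooth dyadic piece of $f$ at a scale $R\gtrsim1$
has norm $\lesssim R^{-1+\max(0,-s')}$ in $H^{s'}$. These norms are summable, and $F$ is bounded in $H^{s'}$.

Iteration and scaling give the bounds on $\partial_x^jf$. They make (\ref{Q}) absolutely convergent and
continuous in $(t,x)$.
\end{proof}

\subsection{The lower barrier.}
Suppose that $h=f-\lambda f_0\ge0$ for some $\lambda\ge0$. Subtracting the two equations,
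\begin{equation}\label{h}
\frac d{dt}\int\varphi\sqrt x\,h\,dx=\iint\D\varphi(x,y)\,h(x)(f+\lambda f_0)(y)\,dxdy
+(p-\kappa\lambda^2)\varphi'(0).
\end{equation}
Let $Y_h(t,R)=\int\vartheta(x/R)\sqrt x\,h\,dx$. By (\ref{Db}),
\begin{equation}\label{hode}
|R\,\partial_tY_h-(p-\kappa\lambda^2)|\lesssim Y_h .
\end{equation}

\begin{prop}\label{barrier}
Every element of $\K$ satisfies $f\ge\sqrt{p_-/\kappa}\;x^{-3/2}$.
\end{prop}
\begin{proof}
Let $\lambda=\inf_\K f(0,1)$. By compactness and Lemma \ref{reg}, the infimum is attained. By invariance,
every element of $\K$ satisfies $f\ge\lambda f_0$. Consider a minimizer and $h=f-\lambda f_0$. Since $h\ge0$ and
$h(0,1)=0$, we have $\partial_tf(0,1)\le0$. On the other hand, expand (\ref{Q}) at $t=0$, $x=1$, using
$\widetilde Q(f_0)=0$ and $h(0,1)=0$:
\[
\widetilde Q(f)(1)=2\lambda\int_0^\infty h(y)H(y)\,dy+\int_0^1h(y)h(1-y)\,dy+2\int_0^\infty h(y)h(1+y)\,dy,
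\]
where
\[
H(y)=|1-y|^{-3/2}+(1+y)^{-3/2}-2\,\1_{y<1}.
\]
By the strict convexity of $f_0$, $H>0$. The three terms are nonnegative, so they all vanish.

Suppose that $\lambda=0$. The same argument then applies at every zero $x$ of $f(0,\cdot)$, and shows that
$x+y$ is a zero whenever $f(0,y)>0$. By Lemma \ref{reg} there are arbitrarily small such $y$. Hence
$f(0,\cdot)=0$ on $[1,\infty)$, which contradicts the same Lemma.

Thus $\lambda>0$, and $h(0,\cdot)\equiv0$. By (\ref{hode}) with $R=1$,
\[
0=Y_h(0,1)\ge e^{-C}Y_h(-1,1)+(p_--\kappa\lambda^2)\int_0^1e^{-Cs}ds .
\]
Therefore $\kappa\lambda^2\ge p_-$.
\end{proof}

\subsection{End of the proof of Theorem \ref{liou}.}
Let $p\equiv P$ and $\lambda=\sqrt{P/\kappa}$. By Proposition \ref{barrier}, $h=f-\lambda f_0\ge0$, and the
flux term in (\ref{h}) vanishes.

Fix $t\le0$ and $r<R$. Let $\rho(s)=r+\lambda(t-s)/2$, and let $s_0$ be defined by $\rho(s_0)=R$. As
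$t-s_0\lesssim R$, (\ref{hode}) gives $Y_h(s,R)\lesssim Y_h(t,R)$ on $[s_0,t]$. We use in (\ref{h}) the test
function $\phi(x/\rho(s))-\psi(x/R)$, and put $w=\int_0^\rho(x/\rho)\sqrt x\,h\,dx$. There are three
contributions.
\begin{itemize}
\item The time derivative of the test function contributes at most $\lambda w/\rho$.
\item We have $\D[\phi(\cdot/\rho)]\le0$, and $\D[\phi(\cdot/\rho)]\le-y^2/\rho^2$ for $y<x<\rho$. Since
$f+\lambda f_0\ge2\lambda y^{-3/2}$, this part of the collision term is at most $-4\lambda w/(3\rho)$.
\item By (\ref{Db}), the part with $\psi$ is $O(Y_h(s,R)/R)$.
\end{itemize}
The sum of the first two is nonpositive. Integrating over $[s_0,t]$, and using $|\phi-\psi|\lesssim\vartheta$
at both ends,
\[
\int\big[\phi(x/r)-\phi(x/R)\big]\sqrt x\,h(t,x)\,dx\lesssim Y_h(t,R).
\]
By (\ref{sum}), Lemma \ref{hole} applies to $Y_j=Y_h(t,2^jr)$ with $\omega=0$, for every $N$. Since the $Y_j$ are
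bounded, $Y_h(t,r)\lesssim(N+1)(1-C_1^{-1})^N\to0$. Hence $h\equiv0$. \qed

\subsection{A variable condensate.}
In case (ii) of Theorem \ref{main} we do not know beforehand that the limit coefficient $\alpha$ is
constant. The following Proposition will allow us to prove it.

\begin{prop}\label{var}
Let $g$ be an ancient solution with $p\equiv P$ and $0<\alpha_-\le\alpha(t)\le\alpha_+$. Put
$\lambda=(P/\kappa\alpha_+)^{1/2}$ and $q=\alpha_+/\alpha_-$. Then $f\ge\lambda f_0$. Moreover, for each
$L>1$ there is $T>0$ such that
\[
\frac1T\int_{-T}^0g_t((1,L])\,dt\le\frac{1+q}2\,\lambda\ln L+C .
\]
The constant $C$ depends only on $\alpha_\pm,P,B$, and $T$ only on these and $L$.
\end{prop}
\begin{proof}
In the time variable $\int_0^t\alpha$ the coefficient is one and the flux is $P/\alpha$. So
$h=f-\lambda f_0\ge0$ by Proposition \ref{barrier}.

Define $\varphi_1$ by $\varphi_1(0)=0$, $\varphi_1'(0)=\ln L$ and $\varphi_1''=-r^{-1}\1_{[1,L]}$. It equals
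$L-1$ on $[L,\infty)$. Use in (\ref{anc}) the compactly supported function $\varphi_1-(L-1)\psi(\cdot/L)$. By
(\ref{I}) and (\ref{Db}),
\begin{equation}\label{avg}
\frac{\alpha_-}T\int_{-T}^0\int_1^LI[f](r)\,\frac{dr}r\,dt\le P\ln L+C+\frac{C_L}T .
\end{equation}
Let $k(x,r)=\int K(r,x,y)f_0(y)dy$. Since $K\ge0$ and $h\ge0$,
\[
I[f](r)\ge\kappa\lambda^2+2\lambda\int k(x,r)h(x)\,dx .
\]
The kernel $k$ is homogeneous of degree $1/2$, and $k\lesssim\min(x,r)^2\max(x,r)^{-3/2}$. By homogeneity,
\[
\int_0^\infty k(x,r)\frac{dr}r=\sqrt x\int_0^\infty k(y,1)y^{-3/2}dy=\kappa\sqrt x .
\]
Hence $\int_1^Lk(x,r)\,dr/r\ge\sqrt x\,(\kappa-Cx^{-2}-C(x/L)^{3/2})$ for $1\le x\le L$, and
\[
\int_1^LI[f]\,\frac{dr}r\ge2\kappa\lambda\,g_t((1,L])-\kappa\lambda^2\ln L-C .
\]
Insert this in (\ref{avg}), use $P/\alpha_-=q\kappa\lambda^2$, and take $T$ large.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{SM}

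\subsection{The rescaled solutions.}
Call a sequence $(t_k,r_k)$ \emph{admissible} if $r_k\to\infty$ and $r_k/(t_k\sqrt{\mu_k})\to0$, where
$\mu_k=\mu(t_k,r_k)$. These are the sequences considered in (\ref{law1}) and (\ref{law2}). For $s\le0$ put
\[
t_k(s)=t_k+\frac{s\,r_k}{\sqrt{\mu_k}},\qquad g^k_s(E)=\sqrt{\mu_k}\;g_{t_k(s)}(r_kE),\qquad
\alpha_k(s)=\frac{m(t_k(s),r_k)}{\mu_k}.
\]
Notice that $t_k(s)/t_k\to1$, uniformly for bounded $s$.

\begin{prop}\label{lim}
Along a subsequence, $\alpha_k\to\alpha$ weakly-$*$, and $g^k_s\to g^\infty_s$ vaguely on $(0,\infty)$ for each
$s\le0$. The limit is an ancient solution with coefficient $\alpha$ and flux $P$. The bound $B$, and positive
upper and lower bounds for $\alpha$, may be chosen independently of the sequence.
\end{prop}
\begin{proof}
Let $s$ range in a bounded interval and let $k$ be large. By Section \ref{Sm}, $\alpha_k\gtrsim1$ and
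$m^*(t_k(s),r_k)\lesssim\mu_k$. By Proposition \ref{Yb}, $\int\vartheta(x/\rho)\,dg^k_s\lesssim1$ for all
$\rho\ge1$, and also for each fixed $\rho<1$ once $k$ is large. In particular, for fixed $\delta\in(0,1)$,
\begin{equation}\label{tails}
\int_{\{x\le\delta\}\cup\{x\ge1/\delta\}}\vartheta\,dg^k_s\lesssim\delta^{1/4},\qquad
\mu_k^{-3/2}g^k_s([0,\delta])=\alpha_k(s)+o(1).
\end{equation}
For $\varphi\in\mathcal T$ and large $k$, (\ref{weak}) becomes
\[
\frac d{ds}\int\varphi\,dg^k_s=\mu_k^{-3/2}\iiint\G\varphi\,d(g^k_s)^{\otimes3}+P\varphi'(0).
\]
The right hand side is bounded by Lemma \ref{kernel}. This gives a subsequence that converges for each $s$.

By Lemma \ref{kernel} and (\ref{tails}), the triples with $b\le\delta$ or $a\ge1/\delta$ contribute
$O(\delta^{1/4})$. Consider the remaining triples, and fix $\delta'<\delta$. Those with $c>\delta'$
contribute $O(\mu_k^{-3/2})$. For those with $c\le\delta'$, $3\G\varphi$ tends to $\D\varphi(a,b)/\sqrt{ab}$
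as $\delta'\to0$, uniformly in $a$ and $b$. The smallest frequency may occupy any of three positions.
Hence, by (\ref{tails}) again,
\[
\mu_k^{-3/2}\iiint\G\varphi\,d(g^k_s)^{\otimes3}=\alpha_k(s)\,\mathcal Q(g^\infty_s)[\varphi]+o(1)
\]
for each $s$, with a bounded error. Integrating in $s$, we obtain (\ref{anc}).
\end{proof}

By Lemma \ref{reg} and a change of time, the limits have densities. Therefore $g^k_s(J)\to g^\infty_s(J)$ for
every interval $J$ with end points in $(0,\infty)$.

\subsection{End of the proof of Theorem \ref{main}.}
In case (i), $\alpha\equiv\eta$ by Proposition \ref{massA}. After a linear change of time, Theorem \ref{liou}
gives $g^\infty_s=(P/\kappa\eta)^{1/2}dx/x$. This holds for every limit, and (\ref{law1}) follows.

Consider case (ii). Let $\alpha_+$ be the supremum of $\operatorname{ess\,sup}\alpha$, and $\alpha_-$ the
infimum of $\operatorname{ess\,inf}\alpha$, over all limits along all admissible sequences. Then
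$0<\alpha_-\le\alpha_+<\infty$. Let $\lambda$ and $q$ be as in Proposition \ref{var}. Fix $L$ large, and the
corresponding $T$. By Propositions \ref{var} and \ref{lim}, and an argument by contradiction, there is
$\Lambda$ with the following property. Whenever $\Lambda\le\rho\le t\sqrt{\mu(\rho)}/\Lambda$, and with
$\tau_\rho=T\rho/\sqrt{\mu(\rho)}$,
\begin{align}
\sqrt{\mu(\rho)}\;g_t((\rho,L\rho])&\ge\lambda\ln L-1,\label{lo}\\
\frac{\sqrt{\mu(\rho)}}{\tau_\rho}\int_{t-\tau_\rho}^tg_s((\rho,L\rho])\,ds&\le\frac{1+q}2\,\lambda\ln L+C .\label{up}
\end{align}
We sum these inequalities over $\rho=L^j$, using
\[
\sum_{1<L^j\le r}\mu(L^j)^{-1/2}\sim\frac{3\,\mu(r)}{2\ln L},\qquad r\to\infty .
\]

Take an admissible sequence with limit $\alpha$. Summing (\ref{lo}) over $\Lambda\le\rho\le r_k/L$ gives
$\alpha\ge\frac32(\lambda-1/\ln L)$.

For an upper bound, average $\alpha_k$ over a fixed interval of $s$. This is an average of
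$m(\cdot,r_k)/\mu_k$ over a time interval whose length is a fixed multiple of $r_k/\sqrt{\mu_k}$. The mass
below $L\Lambda$ is bounded, by Proposition \ref{massB}. The mass in $[r_k/\ln r_k,r_k]$ is
$O(\ln\ln r_k)=o(\mu_k)$, by Proposition \ref{Yb}. For $\rho\le r_k/\ln r_k$ we have
$\tau_\rho=o(r_k/\sqrt{\mu_k})$, uniformly. The time interval is then covered by windows of length $\tau_\rho$
with a negligible excess, and (\ref{up}) applies to each window. We conclude that, almost everywhere,
\[
\alpha\le\frac32\Big(\frac{1+q}2\,\lambda+\frac C{\ln L}\Big).
\]

Letting $L\to\infty$,
\[
\frac32\lambda\le\alpha_-\le\alpha_+\le\frac32\lambda\cdot\frac{1+q}2 .
\]
Hence $q\le(1+q)/2$, and so $q=1$. Every limit has then the same constant coefficient
$\alpha=\frac32\lambda$, where $\lambda=(P/\kappa\alpha)^{1/2}$. This gives $\lambda^3=2P/(3\kappa)$. By Theorem
\ref{liou}, $g^\infty_s=\lambda\,dx/x$, which is (\ref{law2}). \qed

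\section{Appendix}
\subsection{Deduction of equation (\ref{weak}).}\label{ded}
Multiply (\ref{WKE}) by $\sqrt{x_1}\,\varphi(x_1)$ and integrate. After relabeling the variables, the
collision term becomes
\[
\iiint_{x_4>0}\frac{\min_i\sqrt{x_i}}{\sqrt{x_1x_2x_3}}
\big[\varphi(x_3)+\varphi(x_4)-\varphi(x_1)-\varphi(x_2)\big]dg^{\otimes3},\qquad x_4=x_1+x_2-x_3 .
\]
The cases $x_3=c$ and $x_3=b$ have weight $(ab)^{-1/2}$, and their sum is the first part of (\ref{G}). The
case $x_3=a$ gives the second part. The triples with $c=0<b$ contribute exactly
$n\,\mathcal Q(g)[\varphi]$, which is the interaction with the condensate studied in \cite{KV,E}.

\subsection{Existence of solutions.}
\begin{prop}\label{exist}
Let $g_0\ge0$ have finite mass and energy. There is a conservative solution with initial datum $g_0$. Given a
measurable function $n$ with $0<n_0\le n(t)\le n_1$, there is also a solution that starts from $g_0$ on
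$(0,\infty)$ and satisfies $g_t(\{0\})=n(t)$.
\end{prop}
\begin{proof}
Push $g_0$ and $S$ forward by $x\mapsto h\lceil x/h\rceil$. On the lattice $h\mathbb N_0$ we have
$|\G\varphi|\lesssim\|\varphi\|_\infty/h$, so (\ref{weak}) is a differential equation in $\ell^1$ with a locally
Lipschitz cubic nonlinearity. In the second problem, the component at the origin is replaced by $n(t)$.
The loss terms in each component are proportional to that component, so positivity is preserved. The
bounds (\ref{energy}) hold uniformly in $h\le1$. Hence the solutions $g^h$ are global, and tight on bounded
time intervals. Since $|\G\varphi|\le2\|\varphi'\|_\infty$, the functions $\int\varphi\,dg^h_t$ are
equicontinuous in time, for the test functions of each problem. For $\varphi\in C^2$ with $\varphi'$ compactly
supported, $\G\varphi$ is bounded and continuous on $[0,\infty)^3$. This allows us to pass to the limit in the
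conservative case.

In the second problem we must also check that no additional mass concentrates at the origin. Integrate
(\ref{coer}) in time, with $\ell=0$. For $\rho\le1$ this gives
$n_0\int_0^Tg^h_t((\rho/2,\rho])^2dt\le C_T\rho$. By summation, $\int_0^Tg^h_t((0,\rho])\,dt\le C_T\sqrt\rho$
uniformly in $h$, and we may pass to the limit again. Bounded Lipschitz test functions are then obtained by
dominated convergence.
\end{proof}

\subsection{The value of $\kappa$.}\label{kap}
Let $G(x)=f((x,\infty))$. Then
\[
I[f](r)=\int_0^rG(y)G(r-y)\,dy-2\int_0^\infty G(y+r)\big[G(y)-G(y+r)\big]dy .
\]
Both sides are quadratic in $f$, and the identity is checked directly on pairs of Dirac measures. For $f=f_0$
we have $G=2x^{-1/2}$, and
\[
I[f_0]=4\pi-8\int_0^\infty\Big(\frac1{\sqrt{y(1+y)}}-\frac1{1+y}\Big)dy=4\pi-16\ln2=\kappa .
\]

\end{document}
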